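\documentclass[11pt]{article}
\usepackage[margin=0.75in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\Z}{\mathbb Z}
\newcommand{\one}{\mathbf 1}
\newcommand{\tO}{\widetilde O}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cZ}{\mathcal Z}

\title{Girth, Minimum Degree and Thresholds for Designs\\ via Absorber Amplification}
\author{Claude}
\date{Autonomous unpublished manuscript}

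\begin{document}
\maketitle

\begin{abstract}
We prove a common generalization of the high girth, minimum degree and random versions of the existence theorem for designs. For all $q>r\ge2$, every large $K_q^r$-divisible $r$-graph of high minimum degree has an $O(n^{r-q})$-spread distribution on $K_q^r$-decompositions of any prescribed girth. For graphs the degree bound is asymptotically optimal, which settles the corrected asymptotic form of a conjecture of Delcourt, Kelly, and Postle. The method is not specific to cliques. It also shows that a large vertex- and edge-transitive hypergraph with small codegrees and a local decoder has a perfect matching whenever it has an integral one.
\end{abstract}

\section{Introduction}

An \emph{$(n,q,r)$-Steiner system} is a family of $q$-subsets of an $n$-set that covers each $r$-subset exactly once. More generally, let $G$ be an $r$-uniform hypergraph, or \emph{$r$-graph}, and call its copies of the complete $r$-graph $K_q^r$ \emph{cliques}. A \emph{packing} is a set of edge-disjoint cliques, and a \emph{$K_q^r$-decomposition} is a packing that covers $G$. A decomposition can exist only if $G$ is \emph{$K_q^r$-divisible}: for $0\le i<r$, the number of edges containing any $i$-set must be a multiple of $\binom{q-i}{r-i}$.

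Divisibility suffices when $G=K_n^r$ and $n$ is large. This was proved by Wilson~\cite{Wi} for $r=2$ and by Keevash~\cite{K14} in general; other proofs appear in~\cite{GKLO,DPI,K24}. Three strengthenings have since been studied intensively.

The first concerns girth. A packing has \emph{girth greater than $g$} if for $2\le j\le g$, any $j$ of its cliques span more than $(q-r)j+r$ vertices. Kwan, Sah, Sawhney, and Simkin~\cite{KSSS} proved Erd\H{o}s's conjecture that Steiner triple systems of high girth exist, and Delcourt and Postle~\cite{DPII} extended this to all $q$ and $r$.

The second replaces $K_n^r$ by an $r$-graph $G$ whose minimum $(r-1)$-degree $\delta(G)$ is large. A \emph{fractional decomposition} gives the cliques nonnegative weights that sum to one at each edge. Let $\delta^*_{q,r}$ be the infimum of those $\delta$ for which every large $n$-vertex $r$-graph with $\delta(G)\ge\delta n$ has one. It is known that $\delta^*_{q,r}<1$ (see~\cite{BKLMO}). Put
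\[
\delta^\circ_{q,r}:=\max\left\{\delta^*_{q,r},\ 1-\tbinom{q+r-1}{r-1}^{-1}\right\}.
\]
Glock, K\"uhn, Lo, Montgomery, and Osthus~\cite{GKLMO} showed that $\delta^\circ_{q,2}$ is the asymptotic minimum degree threshold for $K_q$-decompositions of graphs. Delcourt and Postle~\cite{DPNW} recently proved Nash-Williams' Conjecture, and in particular that $\delta^\circ_{3,2}=3/4$. For hypergraphs, Henderson and Postle~\cite{HP} found decompositions above a bound of the same form, with second term $1-c_r/\binom q{r-1}$.

The third allows only a random set of cliques, each available independently with probability $p$. Kang, Kelly, K\"uhn, Methuku, and Osthus~\cite{KKKMO} conjectured that the threshold for Steiner systems is $n^{r-q}\log n$, the order needed to cover every edge. The case $r=1$ is due to Johansson, Kahn, and Vu~\cite{JKV}. The case $(q,r)=(3,2)$ was settled by Jain and Pham~\cite{JP} and by Keevash~\cite{K22}, following~\cite{SSS,KKKMO}. For $r=2$ and general $q$, Delcourt, Kelly, and Postle~\cite{DKP} showed that $p\ge n^{-(q-6)/2}$ suffices. They also proposed that the three strengthenings hold together.

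\begin{conj}[Delcourt, Kelly, and Postle~\cite{DKP}]\label{conj}
Fix $q\ge3$ and $g$. Let $G$ be a $K_q$-divisible $n$-vertex graph with $\delta(G)\ge(1-\frac1{q+1})n$, and let $p=\omega(n^{2-q}\log n)$. Then asymptotically almost surely a $p$-random set of cliques of $G$ contains a decomposition of girth at least $g$.
\end{conj}

For $q\ge4$ the constant has to be corrected, because Delcourt, Henderson, Lesgourgues, and Postle~\cite{DHLP2} showed that $\delta^\circ_{q,2}>1-\frac1{q+1}$. Postle's survey~\cite{Po} names a theorem unifying the three directions as a long-term goal. Some combinations of two directions are known. Girth and minimum degree were combined for triangles in~\cite{DHLP1}, and Lesgourgues and Postle~\cite{LP} found high girth Latin squares at $p=n^{-1+o(1)}$. Our main result combines all three, in every uniformity.

\begin{thm}\label{thm:main}
For all integers $q>r\ge2$ and $g\ge3$ and every real $\eps>0$, there is a constant $C$ with the following property. Let $G$ be a $K_q^r$-divisible $n$-vertex $r$-graph with $\delta(G)\ge(\delta^\circ_{q,r}+\eps)n$, and let $p\ge Cn^{r-q}\log n$. Then asymptotically almost surely a $p$-random set of cliques of $G$ contains a $K_q^r$-decomposition of $G$ of girth greater than $g$.
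\end{thm}

The order of $p$ is optimal for all $q$ and $r$. For graphs the constant $\delta^\circ_{q,2}$ is optimal as well. For triangles we obtain Conjecture~\ref{conj} with $(3/4+\eps)n$ in place of $3n/4$. The case $G=K_n^r$ gives the high girth form of the conjecture in~\cite{KKKMO}, which was also suggested in~\cite{DKP}.

A random decomposition $\cM$ is \emph{$\pi$-spread} if $\PP[\cS\subseteq\cM]\le\pi^{|\cS|}$ for every packing $\cS$. By the theorems of Frankston, Kahn, Narayanan, and Park~\cite{FKNP} and Park and Pham~\cite{PP}, a $p$-random set of cliques then contains a member of its support asymptotically almost surely, once $p$ is a large constant times $\pi\log n$. So it suffices to prove the following.

\begin{thm}\label{thm:spread}
For $G$ as in Theorem~\ref{thm:main} and $n$ sufficiently large, there is an $O(n^{r-q})$-spread distribution on the $K_q^r$-decompositions of $G$ of girth greater than $g$.
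\end{thm}

The proof uses no earlier existence theorem for Steiner systems, and its main step applies to general hypergraphs. This gives our second result. An \emph{integral perfect matching} assigns integers, possibly negative, to the edges of a hypergraph so that the sum at each vertex is one.

\begin{thm}\label{thm:transitive}
For all integers $k\ge3$ and $m,b\ge2$ and every real $\eps>0$, the following holds for large $N$. Let $H$ be a vertex-transitive and edge-transitive $k$-graph on $N$ vertices, of degree $D\ge1$, in which any two vertices lie in at most $N^{-\eps}D$ edges. Suppose that $m$ times the indicator vector of some vertex is a signed sum of at most $b$ indicator vectors of edges. Then $H$ has a perfect matching if and only if it has an integral perfect matching.

In that case, for fixed $0<\eta\le\eps/2$, an $(N^\eta/D)$-random set of edges contains a perfect matching asymptotically almost surely.
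\end{thm}

Symmetry, local decodability and divisibility are also the main hypotheses in the general existence theorem of Kuperberg, Lovett, and Peled~\cite{KLP}. Their structures cover every vertex many times, and Theorem~\ref{thm:transitive} is a counterpart of index one for bounded uniformity. It contains the existence of Steiner systems, by Theorem~\ref{thm:GJW} below. It also contains the existence of subspace Steiner systems, due to Keevash, Sah, and Sawhney~\cite{KSS}. There the decoder comes from Kantor~\cite{Ka} and the integral solution from Ray-Chaudhuri and Singhi~\cite{RS}.

Several questions remain. We do not remove the term $\eps n$, so the exact triangle case of Conjecture~\ref{conj} is not settled here. For $r\ge3$ we do not claim that $\delta^\circ_{q,r}$ is optimal. The decoder in Theorem~\ref{thm:transitive} forces the incidence matrix to have full rank, which excludes partite problems. Finally, our proof gives no efficient algorithm.

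\section{Proof Overview}

\subsection{Absorbers without Boosters}

As in refined absorption~\cite{DPI}, we set aside a reserve and an \emph{omni-absorber}, which can be decomposed together with any divisible part of the reserve. A nibble then covers everything else. In~\cite{DKP} the absorber is made spread using boosters of bounded size, and the authors explain why this loses a factor of two in the exponent. We use bounded configurations only to compare probabilities. They need not be present among the sampled cliques.

\subsection{Amplifying a Random Absorber}

Consider a \emph{random} set that absorbs each divisible leftover with probability at least $e^{-\ell}$. On $N$ vertices this is easy to arrange with $\ell=N$: guess the leftover. We show how to divide $\ell$ by a small power of $N$. After boundedly many rounds the success probability is $1-o(1)$.

For a random set $y$, let $d(y)$ be minus the logarithm of the probability that $y$ is absorbed. Adding an edge to $y$ cannot increase $d$, and typically $0\le d\le\ell$. So adding an edge usually has little effect on which absorbers succeed. It follows that a successful absorber carries much less than $\ell$ units of information about the part of $y$ inside a sparse random set $X$. We freeze $y$ outside $X$ and add it to the absorber, which then does much better on a random subset of $X$. A last step converts this average-case guarantee into one for every leftover in a new reserve.

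The main difficulty is that adding random edges does not preserve product measure. Lemma~\ref{lem:cov} bounds the resulting error by a small multiple of the very quantity that we are estimating.

\subsection{Outline of Paper}

Section~\ref{s:prelim} collects tools, and Section~\ref{s:abs} proves the general omni-absorber theorem. Section~\ref{s:gen} verifies its hypotheses for transitive hypergraphs, proving Theorem~\ref{thm:transitive}, and then for cliques. There we place the absorber in a random subgraph of density $n^{-\alpha}$. Its cliques then have density far below $n^{r-q}$, which gives room for both girth and spread. Section~\ref{s:nibble} gives an optimally spread high girth nibble, and Section~\ref{s:proof} proves Theorem~\ref{thm:spread}.

\section{Preliminaries}\label{s:prelim}

All hypergraphs have at most $N$ vertices, where $N\to\infty$, unless they are said to be infinite. A quantity is \emph{negligible} if it is $N^{-\omega(1)}$. An event holds \emph{with overwhelming probability} (w.o.p.) if its failure probability is negligible, and a.a.s.\ if this probability is $o(1)$. The notation $\tO$ hides constant powers of $\log N$. We write $V_p$ for a binomial random subset of $V$ of density $p$. \emph{Disjoint random sets} are formed by assigning the vertices independently.

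\subsection{Lattices}

We identify a hypergraph with its edge set and a set with its indicator vector. For a hypergraph $H$ on $V$, let $\Lambda=\Lambda(H)\subseteq\Z^V$ be the group generated by the edges. A \emph{link} of $v$ is a set $K\setminus\{v\}$ with $v\in K\in H$. Given constants $m$ and $b$, a \emph{certificate} for $z\in\Z^V$ expresses $z$ as a sum of at most $b$ terms $\pm K$ with $K\in H$. A \emph{decoder} for $v$ is a certificate for $m\{v\}$.

For an $r$-graph $J$, let $\cK(J)$ be the hypergraph whose vertices are the edges of $J$ and whose edges are the cliques of $J$.

\begin{thm}[Graver and Jurkat~\cite{GJ}, Wilson~\cite{W73}]\label{thm:GJW}
If $n\ge q+r$, then $\Lambda(\cK(K_n^r))$ consists of all integer vectors that satisfy the divisibility conditions. In particular, it contains $m\{e\}$ for every edge $e$, for some $m=m(q,r)$.
\end{thm}

\subsection{Concentration}

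Besides Chernoff bounds, we use the following standard inequalities. In each, $\delta\le1$.
\begin{enumerate}[(T1)]
\item (McDiarmid~\cite{Mc}.) Take a measure of total mass $O(1)$ on sets of bounded size, in which the sets through any vertex have mass at most $\delta$. Color the vertices independently. Then w.o.p.\ the mass of the sets with a given color pattern is within $\tO(\sqrt\delta)$ of its mean.
\item (Kim and Vu~\cite{KV}.) Take a multilinear polynomial of bounded degree with nonnegative coefficients in $N^{O(1)}$ independent indicators. Suppose its mean is at most $\mu$ and each partial derivative of positive order has mean at most $\mu'\le\mu$. Then w.o.p.\ it is within $\tO(\sqrt{\mu\mu'})$ of its mean.
\item (Matrix Bernstein~\cite{Tr}.) Let $S_i$ be independent matrices of order at most $N$. If each $S_i$, $\sum\E S_iS_i^{\mathsf T}$ and $\sum\E S_i^{\mathsf T}S_i$ have operator norm at most $\delta$, then w.o.p.\ $\sum(S_i-\E S_i)$ has norm $\tO(\sqrt\delta)$.
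\item (Freedman~\cite{Fr}.) A martingale whose jumps and predictable quadratic variation are at most $\delta$ stays within $\tO(\sqrt\delta)$ of its initial value w.o.p.
\item (Hypercontractivity~\cite{OD}.) A polynomial $f$ of bounded degree in independent indicators with means in $[1/4,3/4]$ satisfies $\|f\|_j\le j^{O(1)}\|f\|_2$ for $j\ge2$.
\end{enumerate}

\subsection{Nibble with Reserves and the Local Lemma}

We need a special case of a theorem of Delcourt and Postle~\cite{DP22}, which is also stated in~\cite{DKP}.

\begin{thm}\label{thm:nibble}
For every $k$ there is $\alpha_0>0$ such that the following holds for large $D$. Consider a $k$-graph with codegrees at most $D^{3/4}$ and disjoint vertex sets $y$ and $R$. Suppose that all degrees inside $y$ lie in $[D-D^{3/4},D]$. Suppose that among the edges with one vertex in $y$ and the rest in $R$, each vertex of $y$ lies in at least $D^{1-\alpha_0}$ and each vertex of $R$ in at most $D$. Then some matching inside $y\cup R$ covers $y$.
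\end{thm}

\begin{lem}\label{lem:IT}
Let the vertices of a graph of maximum degree $\Delta$ be partitioned into classes of size at least $h\ge20\Delta$, where $h$ is a positive integer. There is a random independent set with one vertex in each class that contains any $j$ given vertices with probability at most $(2/h)^j$.
\end{lem}

\begin{proof}
Shrink the classes to size $h$ and choose a uniform vertex from each. Each edge is chosen with probability at most $h^{-2}$, and this event shares a variable with at most $2h\Delta$ others. Condition on choosing no edge. By the Local Lemma distribution (\cite{HSS}, in the form stated in~\cite{DKP}), the probability in question is at most $h^{-j}\exp(6j\Delta/h)$.
\end{proof}

\subsection{Mutual Information}

We write $I$ for mutual information and $\|w-w'\|$ for the total variation distance between two distributions.

\begin{lem}\label{lem:info}
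Let $\xi=(\xi_i)$ have independent coordinates, each taking each of its values with probability at least $1/C$. Let $\xi^{(i)}$ be obtained by resampling coordinate $i$. If $A$ has law $w_\xi$ given $\xi$, then $I(A;\xi)\le2C\sum_i\E\|w_\xi-w_{\xi^{(i)}}\|$.
\end{lem}

\begin{proof}
The chain rule and independence give $I(A;\xi)\le\sum_iI(A;\xi_i\mid\xi_{-i})$. Let $\bar w=\E[w_\xi\mid\xi_{-i}]$, so $w_\xi\le C\bar w$. The relative entropy of $w_\xi$ with respect to $\bar w$ is at most $\sum w_\xi(w_\xi/\bar w-1)\le2C\|w_\xi-\bar w\|$. Now use convexity.
\end{proof}

\section{Sparse Omni-Absorber Theorem}\label{s:abs}

Fix integers $k\ge3$ and $m,b\ge2$ and reals $0<\eta\le\eps$. Put $\beta=\exp(-\sqrt{\log N})$, and let $N^\eta\le M\le N^\eps$. Let $H$ be a $k$-graph on $V$ with positive edge weights $c_K$, in which certain sets of edges are designated as \emph{conflicts}. Form $H'$ by keeping each edge $K$ independently with probability $Mc_K$.

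A set of vertices is \emph{matchable} if it is the union of a matching of $H'$ that contains no conflict. An edge $K\in H$ is \emph{blocked} if it lies in a conflict whose other members are all in $H'$. Let $B$ be the set of blocked edges, and let $H''=H'\setminus B$. Adding a disjoint edge of $H''$ to a matchable set keeps it matchable. We assume the following.

\begin{enumerate}[({A}1)]
\item The edges through any vertex have total weight $1\pm N^{-\eps}$. Those through any two vertices have total weight at most $N^{-\eps}$.
\item Each vertex $v$ has a random decoder whose edges contain any given vertex $u\ne v$ with probability at most $N^{-\eps}$. For each edge $K$, the probabilities that $K$ appears in these decoders sum to at most $bc_K$.
\item W.o.p., at every vertex, the blocked edges have total weight at most $N^{-\eps}$ and only $\tO(1)$ of them lie in $H'$.
\item Let $\sigma>0$ be any sufficiently small constant, let $s=N^{-\sigma}$, and let $Y=V_\beta$ be independent of $H'$. Then a.a.s.\ $(Y,H')$ admits a random construction that samples $X=Y_s$ and, except with probability $o(1)$, outputs a set $\cZ\subseteq\Z^X$, a certificate for each member of $\cZ$, and a decoder for each vertex of $X$, such that:
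\begin{itemize}
\item $\cZ\cup m\Z^X$ generates $\Lambda\cap\Z^X$, and each vertex is in the support of $\tO(1)$ members of $\cZ$;
\item the output uses only edges of $H[Y]\setminus B$, and given $(Y,H')$, the expected number of appearances of any edge $K$ is at most $N^{o(1)}sc_K$.
\end{itemize}
\end{enumerate}

\begin{thm}[Sparse Omni-Absorber Theorem]\label{thm:abs}
Assume \textup{(A1)--(A4)}, and let $Z=V_\beta$ be independent of $H'$. Then a.a.s.\ every set $S\in\Lambda$ with $V\setminus Z\subseteq S\subseteq V$ is matchable.
\end{thm}

\subsection{Random Sets and Cosets}

Let $\sigma_0>0$ be a sufficiently small constant. The random sets below are independent of $H'$. Let $Y$ and $R$ be disjoint random sets of densities $p,p'\ge N^{-2\sigma_0}$. By (A1), (A3), (T1) and Chernoff bounds, the following hold w.o.p. The hypergraph $H'$ has degrees at most $2M$ and codegrees $\tO(1)$. For all $v\in V$ and $j$, the unblocked edges whose link at $v$ has $j$ vertices in $R$ and the rest in $Y$ have total weight
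\begin{equation}\label{eq:deg}
(1\pm M^{-1/3})\tbinom{k-1}{j}(p')^jp^{k-1-j}.
\end{equation}
The number of them in $H''$ satisfies the same estimate multiplied by $M$.

From now on all densities are at least $N^{-\sigma_0}$. By (A2), $m\Z^V\subseteq\Lambda$, so $\Gamma=\Z^V/\Lambda$ is finite. With $Y$ fixed, let $\PP_t$ and $\E_t$ refer to $y=Y_t$, where $t\in[1/4,1/2]$. Norms of polynomials in $y$ are taken under $\PP_t$.

\begin{lem}\label{lem:equi}
W.o.p.\ $Y=V_p$ has the following properties for all $t$ and all cosets $\gamma\in\Gamma$.
\begin{enumerate}[(i)]
\item If an event $\cA$ depends on $\tO(1)$ coordinates, then $|\Gamma|\,\PP_t[\cA,\ y\in\gamma]=(1\pm e^{-N^{\Omega(1)}})\PP_t[\cA]$.
\item If $f$ is a polynomial of bounded degree and $2\le j\le\log^2N$ is even, then $\E_t[f^j\mid y\in\gamma]^{1/j}\le j^{O(1)}\|f\|_2$.
\end{enumerate}
\end{lem}

\begin{proof}
Split $Y$ randomly into $T=\lfloor N^{\sigma_0}\rfloor$ parts. By \eqref{eq:deg}, every vertex has a link in every part. A character of $\Gamma$ is a vector $\theta\in\Z_m^V$ that sums to zero on each edge, so it is determined by its restriction to any one part.

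Fix the coordinates on which $\cA$ depends. At least $T/2$ parts avoid them. Suppose the smallest support of $\theta\ne0$ on such a part has size $j\ge1$. Then $\exp(2\pi i\,\theta\cdot y/m)$ has conditional mean of modulus $e^{-\Omega(jT)}$, and there are at most $T(mN)^j$ such $\theta$. Summing over $j$ and applying Fourier inversion proves (i).

For (ii), expand $f^j$ into $N^{O(j)}$ terms, each depending on $O(j)$ coordinates and bounded by $O(\|f\|_2)^j$. Apply (i) to each term, and then (T5).
\end{proof}

Thus, even conditionally on a coset, $|f|=\tO(\|f\|_2)$ w.o.p., and the exceptions contribute a negligible multiple of $\|f\|_2$ to the mean of $|f|$.

Call $y$ \emph{typical} if, for every $v\in Y$, the proportions of links of $v$ in $Y$ that lie inside $y$ and that avoid $y$ are $t^{k-1}\pm M^{-1/3}$ and $(1-t)^{k-1}\pm M^{-1/3}$, respectively. We require this both when counting in $H''$ and when weighting by $c$ in $H\setminus B$. These proportions have variance $\tO(p^{-2k}/M)$, so $y$ is typical w.o.p.\ on every coset.

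\subsection{A Covariance Inequality}

We first invert the incidence matrix.

\begin{lem}\label{lem:inverse}
There is a constant $C_0$, independent of $\sigma_0$, such that the following holds w.o.p.\ for $Y=V_p$ and $\tau=(2/p)^{C_0}$. There are reals $Q_{Kv}$, for $K\in H''[Y]$ and $v\in Y$, with
\[
\sum_{K\ni u}Q_{Kv}=\one_{u=v},\qquad\sum_v|Q_{Kv}|\le\tau/M,\qquad\sum_K|Q_{Kv}|\le\tau.
\]
\end{lem}

\begin{proof}
By (A2) and (T1), the decoder of each $v\in Y$ lies inside $Y$ with probability at least $p^{kb}/2$. Condition on this, and let $Q^0_{Kv}$ be the expected coefficient of $K$ divided by $m$. If $\mathsf A$ is the incidence matrix of $H[Y]$, then $\mathsf AQ^0=\mathsf I$. Also $\sum_K|Q^0_{Kv}|\le b$ and $\sum_v|Q^0_{Kv}|\le\tau_0c_K$, where $\tau_0=2b^2p^{-kb}$.

Put $Q^1_{Kv}=Q^0_{Kv}\one_{K\in H'}/(Mc_K)$. Its absolute row sums are at most $\tau_0/M$, and w.o.p.\ its absolute column sums are at most $2b$. The matrix $\mathsf AQ^1$ has mean $\mathsf I$ and is a sum of independent matrices of rank at most one, indexed by $K$. Bounding the two variance matrices by their absolute row sums, we may apply (T3) with $\delta=O(\tau_0^2/M)$.

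Obtain $Q^2$ by setting the blocked rows of $Q^1$ to zero. By (A3), $\mathsf A(Q^1-Q^2)$ has absolute row sums $\tO(\tau_0/M)$ and column sums $O(1)$, so its operator norm is $\tO(\sqrt{\tau_0/M})$. Hence $\mathsf E=\mathsf I-\mathsf AQ^2$ has operator norm at most $M^{-1/3}$, and absolute row and column sums $O(\tau_0)$. The corresponding sums for $\mathsf E^j$ are at most $\min\{O(\tau_0)^j,\sqrt NM^{-j/3}\}$. Take $Q=Q^2\sum_{j\ge0}\mathsf E^j$, using the first bound for $j\le6/\eta$ and the second otherwise.
\end{proof}

We choose $\sigma_0$ small enough that $\tau\le M^{1/10}$. Let $\chi_v=(y_v-t)/\sqrt{t(1-t)}$ and $\chi_S=\prod_{v\in S}\chi_v$. These products are orthonormal. For $f=\sum\hat f(S)\chi_S$, put
\[
\partial_vf=\sum_{S\ni v}\hat f(S)\chi_{S\setminus\{v\}},\qquad\|f\|_*=\max_v\|\partial_vf\|_2.
\]
For a function $F$ on subsets of $Y$, put
\[
\nabla_SF(y)=F(y\cup S)-F(y\setminus S),\qquad\cE_t(F)=\frac1M\sum_{K\in H''[Y]}\E_t|\nabla_KF|.
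\]
The polynomial $G_S=t^{-|S|}\one_{S\subseteq y}-(1-t)^{-|S|}\one_{S\cap y=\emptyset}$ satisfies $\E_t[FG_S]=\E_t\nabla_SF$. It has mean zero, and its linear part is $\sum_{v\in S}\chi_v/\sqrt{t(1-t)}$.

\begin{lem}\label{lem:cov}
W.o.p.\ the following holds for all $t$ and $\gamma$. If $|F|\le N|\Gamma|\one_\gamma$, and $f$ has mean zero and degree at most $k$, then
\[
|\E_t[Ff]|\le\|f\|_*\big(\tO(\tau)\,\cE_t(F)+N^{-5}\big).
\]
\end{lem}

\begin{proof}
We describe a step that applies to any $f$ of mean zero and bounded degree. Write $f=\sum_v\chi_vh_v$, where $h_v=\sum_{S\ni v}\hat f(S)\chi_{S\setminus\{v\}}/|S|$. Then $\|h_v\|_2\le\|f\|_*$, and $\sum_v\|\partial_xh_v\|_2^2\le\|f\|_*^2$ for every vertex $x$. Let $J_K=\sum_vQ_{Kv}h_v$. Lemma~\ref{lem:inverse} and Cauchy--Schwarz give
\begin{equation}\label{eq:J}
\sum_{K\ni u}J_K=h_u,\qquad\|J_K\|_2\le\frac\tau M\|f\|_*,\qquad\sum_K\|\partial_xJ_K\|_2^2\le\frac{\tau^2}M\|f\|_*^2.
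\end{equation}
Expand $J_K=\sum_{T\subseteq K}\chi_TJ_{K,T}$, where $J_{K,T}$ involves no variable of $K$. Since $h_u$ does not involve $\chi_u$,
\[
f=\sum_K\sum_{u\in K}\ \sum_{T\subseteq K\setminus\{u\}}\chi_{T\cup\{u\}}J_{K,T}.
\]
Let $P_K=\sqrt{t(1-t)}\,J_{K,\emptyset}$ and $f'=f-\sum_KP_KG_K$. The terms with $T=\emptyset$ cancel. So $f'$ is a sum of terms $\chi_SP_{K,S}$ with $S\subseteq K$ and $|S|\ge2$, where $P_{K,S}$ is a combination of the $J_{K,T}$ with bounded coefficients. In particular, $f'$ has mean zero and bounded degree.

Since codegrees are $\tO(1)$, each monomial occurs in only $\tO(1)$ of these terms. By \eqref{eq:J},
\[
\|\partial_xf'\|_2^2\le\tO(1)\Big(\sum_{K\ni x}\|J_K\|_2^2+\sum_K\|\partial_xJ_K\|_2^2\Big)=\tO(\tau^2/M)\|f\|_*^2.
\]
Thus $\|f'\|_*\le M^{-1/3}\|f\|_*$.

As $P_K$ involves no variable of $K$, we have $\E_t[FP_KG_K]=\E_t[P_K\nabla_KF]$. Moreover, $\nabla_KF$ vanishes unless $y\setminus K\in\gamma$. By Lemma~\ref{lem:equi} and \eqref{eq:J}, the sum of these expectations has absolute value at most $\tO(\tau)\|f\|_*\cE_t(F)$, plus a negligible multiple of $\|f\|_*$.

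Repeat the step with $f'$. After $O(1/\eta)$ steps the remainder has $2$-norm at most $N^{-10}\|f\|_*$. By Lemma~\ref{lem:equi}, it contributes $O(N^{-9})\|f\|_*$.
\end{proof}

Call such an $F$ \emph{decreasing} if $\nabla_KF\le0$ for all $K\in H''[Y]$. The polynomial $f=M^{-1}\sum_{K\in H''[Y]}G_K-p^{k-1}\sum_{v\in Y}G_{\{v\}}$ has $\|f\|_*=O(M^{-1/3})$, by \eqref{eq:deg} and the codegree bound. For decreasing $F$, Russo's formula gives $p^{k-1}\frac d{dt}\E_tF=-\cE_t(F)-\E_t[Ff]$. Hence
\begin{equation}\label{eq:decay}
\frac d{dt}\E_tF\le-\tfrac12\cE_t(F)+N^{-4}.
\end{equation}
The next lemma uses this decay to pay for inserting an arbitrary sparse set.

\begin{lem}\label{lem:insert}
Let $Y$ and $R$ be disjoint random sets of densities $p$ and $p'\le\beta^{1/2}p/\tau$. W.o.p.\ the following holds for all $L\subseteq R$, $\gamma\in\Gamma$ and $t_0\in[1/4,1/3]$. Suppose $d:2^{Y\cup L}\to[0,N]$ does not increase when a disjoint edge of $H''$ is added to its argument. Then
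\[
\E_{1/2}[d(y\cup L)\mid y+L\in\gamma]\le2\,\E_{t_0}[d(y)\mid y\in\gamma]+N^{-3}.
\]
\end{lem}

\begin{proof}
For $L'\subseteq L$, the function $F_{L'}(y)=|\Gamma|\one[y+L'\in\gamma]\,d(y\cup L')$ is decreasing. Let $\Phi(t,u)$ and $\cE$ be the averages of $\E_tF_{L'}$ and $\cE_t(F_{L'})$ over $L'=L_u$. By \eqref{eq:decay}, $\partial_t\Phi\le-\cE/2+N^{-4}$.

For $v\in L$, let $S_v$ be a uniformly random link of $v$ in $H''$ that lies inside $Y$. Define polynomials of mean zero by
\[
f_v^+(y)=1-t^{1-k}\PP[S_v\subseteq y],\qquad f_v^-(y)=(1-t)^{1-k}\PP[S_v\cap y=\emptyset]-1.
\]
If $v\notin L'$, then $F_{L'\cup\{v\}}(y\cup S_v)\le F_{L'}(y\setminus S_v)$. Averaging gives
\[
\E_tF_{L'\cup\{v\}}-\E_tF_{L'}\le\E_t[F_{L'\cup\{v\}}f_v^+]+\E_t[F_{L'}f_v^-].
\]
Therefore $u(1-u)\partial_u\Phi$ is at most the average of $\E_t[F_{L'}f_{L'}]$, where
\[
f_{L'}=(1-u)\sum_{v\in L'}f_v^++u\sum_{v\in L\setminus L'}f_v^-.
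\]
By \eqref{eq:deg}, $\|f_{L'}\|_*=O(\max_x\sum_v\PP[x\in S_v])=O(p'/p)$. So Lemma~\ref{lem:cov} gives $u(1-u)\partial_u\Phi\le\tO(\beta^{1/2})\cE+N^{-5}$.

As $t$ goes from $t_0$ to $1/2$, let $\log\frac u{1-u}$ increase linearly from $-\log^2N$ to $\log^2N$. Along this path, $d\Phi/dt\le2N^{-4}$. W.o.p.\ $L'=\emptyset$ at its start and $L'=L$ at its end. The result follows from Lemma~\ref{lem:equi}(i).
\end{proof}

\subsection{Compression}

Fix $\sigma>0$ small enough for (A4), with $(C_0+2)\sigma\le\sigma_0$, and put $s=N^{-\sigma}$. In this subsection $Y=V_\beta$ and $H^*=H[Y]\setminus B$. Suppose we are given $t$, $\gamma$, and a probability distribution $w_y$ on a fixed finite set for each subset $y$ of $Y$ lying in $\gamma$. Draw $y$ from $\PP_t$ conditioned on $\gamma$, and then draw $A$ from $w_y$. Define
\[
\kappa(K)=\E\big[\one_{K\cap y=\emptyset}\|w_{y\cup K}-w_y\|\big],\qquad\cE^*=\sum_{K\in H^*}c_K\kappa(K).
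\]

\begin{lem}\label{lem:compress}
A.a.s.\ $(Y,H')$ has the following property. For any such data, a.a.s.\ $X=Y_s$ satisfies
\[
I(A;\,y\cap X\mid y\setminus X)\le s^{4/5}\cE^*+N^{-5}.
\]
\end{lem}

\begin{proof}
A \emph{random edge at $u$} is an edge of $H^*$ through $u$, chosen with probability proportional to its weight. Let $\bar\kappa(u)$ be the mean of $\kappa$ on such an edge, and put $\hat\kappa(K)=\kappa(K)+\sum_{u\in K}\bar\kappa(u)$. Then $\sum_{K\in H^*}c_K\hat\kappa(K)=(k+1)\cE^*$.

\medskip\noindent\emph{Step 1: local moves.} Let $z=\sum_{i=1}^j\pm K_i$, with $K_i\in H^*$ and $j=O(1)$. We claim that, up to a negligible error,
\begin{equation}\label{eq:move}
\E\big[\one[y+z\in\{0,1\}^Y]\,\|w_{y+z}-w_y\|\big]=O\Big(\sum_i\hat\kappa(K_i)\Big).
\end{equation}
For each $u\in\bigcup K_i$, choose a list of $2j+2$ independent random edges at $u$. If $y$ is typical, then with probability $\Omega(1)$ all their links are pairwise disjoint and avoid $\bigcup K_i$, the first $j+1$ links of each list lie inside $y$, and the others avoid $y$.

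In that case we can insert $u$ into the current set by adding the first edge of its list whose link is absent. We can delete $u$ by removing the last edge whose link is present. For each $i$ in turn, use these operations to make $K_i$ entirely absent or entirely present, and then add or remove it according to its sign. Finally, use the operations to give each $u$ its value in $y+z$.

Insertion and deletion preserve $y_u$ minus the number of links present in the list of $u$. The other steps change this quantity by $z_u$ in total. So every list returns to its initial state, and we arrive at $y+z$. For fixed lists, all sets visited differ from $y$ only on a fixed bounded set, so their probabilities are within a constant factor of that of $y$. The triangle inequality, averaged over the lists, gives \eqref{eq:move}.

\medskip\noindent\emph{Step 2: counters.} Run the construction in (A4). Give each $v\in X$ a sequence of $\lceil2\log^2N\rceil$ \emph{sites}, each a list of $m-1$ independent random edges at $v$. Order all the sites. A site is \emph{clean} if its links are pairwise disjoint and avoid both $X$ and the links of earlier sites.

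Fix $v$. Each other vertex decides independently whether to join $X$ and which sites to take. The probability that a random link of $v$ meets $X$ or these sites is therefore at most a sum of independent terms. Each term is at most $N^{-\eps+o(1)}$, and the sum has mean at most $N^{o(1)}s$, so it is $o(1)$ w.o.p. It follows that w.o.p.\ every $v\in X$ has at least $\log^2N$ clean sites. Fix such an outcome.

A clean site is in \emph{state} $j\in\{0,\dots,m-1\}$ if its first $j$ links lie inside $y$ and the others avoid $y$. Let $\pi_j$ be the $\PP_t$-probability of this. Using an independent coin, declare a site in state $j$ \emph{active} with probability $\min_i\pi_i/\pi_j$. The \emph{counter} of $v$ is its first active site, and $j_v$ denotes its state. By Lemma~\ref{lem:equi}(i), w.o.p.\ all counters exist. Since $y$ has entropy at most $N$, the exceptions contribute a negligible amount of information.

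Let $\cB$ record which sites are active, together with $y$ outside $X$ and the counters. Given $\cB$, and before conditioning on $\gamma$, the $j_v$ are uniform and independent of each other and of $y\cap X$. So $a=(y_v-j_v)_{v\in X}$ is uniform in $\Z_m^X$ and independent of $y\cap X$.

A link of $v$ equals $-\{v\}$ in $\Gamma$, so the coset of $y$ is determined by $\cB$ and $a$. Conditioning on $\gamma$ therefore leaves the law of $y\cap X$ unchanged and makes $a$ uniform on a coset of $(\Lambda\cap\Z^X)/m\Z^X$. By (A4), we may sample it as
\[
a=a_0(\cB)+\sum_{z\in\cZ}\zeta_zz,
\]
with independent uniform $\zeta_z\in\Z_m$. Thus, given $\cB$, the set $y$ is a function of the independent variables $(y_v)_{v\in X}$ and $(\zeta_z)_{z\in\cZ}$.

\medskip\noindent\emph{Step 3: information.} Since $\cB$ is a function of $y\setminus X$ and the coins, $I(A;y\cap X\mid y\setminus X)\le I(A;y\mid\cB)$. We bound the latter by Lemma~\ref{lem:info}.

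Resampling $y_v$ changes $y$ by a bounded integer combination of $m\{v\}$ and the edges of the counter of $v$. Resampling $\zeta_z$ changes $y$ by a bounded integer combination of $z$ and the same vectors for $v$ in the support of $z$. For each variable there are $\tO(1)$ possible changes, over all choices of counters. Expand each change using the certificates and decoders, and apply \eqref{eq:move}.

Each vertex is in $\tO(1)$ supports. So, up to a negligible error, $I(A;y\mid\cB)$ is at most $\tO(1)$ times the sum of $\hat\kappa$ over all edges appearing in certificates, decoders and sites. Each edge $K$ appears at most $N^{o(1)}sc_K$ times in expectation. The sum therefore has mean at most $N^{o(1)}s\cE^*$, and Markov's inequality completes the proof.
\end{proof}

\subsection{Proof of the Sparse Omni-Absorber Theorem}

\begin{definition}
Let $W$ and $R$ be disjoint. An \emph{$\ell$-absorber for $R$ in $W$} is a random set $A\subseteq W$ such that $\PP[A\cup L\text{ is matchable}]\ge e^{-\ell}$ for every $L\subseteq R$ with $L\in\Lambda$. Here $H'$ is fixed, and the probability is over $A$.
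\end{definition}

A \emph{reserve} is a random set of density $s^{C_0+2}$. Let $R$ be a reserve and let $Y$ be a disjoint random set of density at least $\beta$. As $\sigma_0$ is small and $k\ge3$, estimate \eqref{eq:deg} shows that w.o.p.\ Theorem~\ref{thm:nibble} applies in $H''$ to every typical $y\subseteq Y$. If $y+R\in\Lambda$, the matching it gives leaves a subset of $R$ that lies in $\Lambda$. Hence any $\ell$-absorber $A$ for $R$ that avoids $Y$ satisfies
\begin{equation}\label{eq:typ}
\PP[A\cup R\cup y\text{ is matchable}]\ge e^{-\ell}\quad\text{for every typical }y\in\Lambda-R.
\end{equation}

\begin{lem}[Amplification]\label{lem:amp}
Let $W,R,Y,R'$ be disjoint random sets, where $Y$ has density $\beta$ and $R,R'$ are reserves. Let $1/N\le\ell\le N$. A.a.s., if there is an $\ell$-absorber for $R$ in $W$, then there is an $s^{1/2}\ell$-absorber for $R'$ in $W\cup R\cup Y$.
\end{lem}

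\begin{proof}
Choose the law $w$ of an $\ell$-absorber by a rule depending only on $W$, $R$ and $H'[W\cup R]$. If none exists, read the quantities below as zero. Put $\gamma=\Lambda-R$, and for $y\subseteq Y$ let
\[
\cA(y)=\{A\subseteq W:A\cup R\cup y\text{ is matchable}\},\qquad d(y)=\min\{N,-\log w(\cA(y))\}.
\]
Call $y\in\gamma$ \emph{good} if $w(\cA(y))\ge e^{-\ell}$. By \eqref{eq:typ}, typical sets in $\gamma$ are good. The function $F=|\Gamma|\one_\gamma d$ is nonnegative and decreasing, and $\E_{1/4}F=O(\ell)$. Choose $t$ uniformly from $[1/4,1/3]$. Integrating \eqref{eq:decay} shows that
\begin{equation}\label{eq:energy}
\E[\cE_t(F)]=O(\ell),
\end{equation}
where the expectation is over $t$, $H'$ and the random sets. All quantities here are $N^{O(1)}$, so events of negligible probability do not matter.

For good $y$, let $w_y$ be $w$ conditioned on $\cA(y)$. Otherwise let $w_y=w$. We next bound $\cE^*$, which involves edges outside $H'$. Let $K\in H^*$ be disjoint from $y$, and define $d^+$ like $d(y)$ but with $\cA(y)\cup\cA(y\cup K)$ in place of $\cA(y)$. If $y$ and $y\cup K$ are good, then comparing both distributions with $w$ conditioned on this union gives
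\[
\|w_{y\cup K}-w_y\|\le(d(y)-d^+)+(d(y\cup K)-d^+)=2(d(y)-d^+)+\nabla_Kd(y).
\]
The right side is always nonnegative.

Let $d^K$ and $F^K$ be the functions obtained when $K$ is added to $H'$. This addition does not alter $w$, or $\cA(y)$, or the fact that $K$ is unblocked. It does ensure that $d^K(y\cup K)\le d^+$. So, up to a negligible error,
\[
\kappa(K)\le2\,\E_t\big[2|\nabla_KF^K|+\nabla_KF\big].
\]
Each $K$ lies in $H'$ independently with probability $Mc_K$. Therefore $\sum_{K\in H^*}c_K\E_t|\nabla_KF^K|$ has the same expectation as $\cE_t(F)$. Also $f=\sum_{K\in H^*}c_KG_K$ has $\|f\|_*=O(1)$, so Lemma~\ref{lem:cov} bounds $\sum_{K\in H^*}c_K\E_t\nabla_KF$ by $N^{o(1)}\cE_t(F)+O(N^{-5})$. By \eqref{eq:energy} and Markov's inequality, a.a.s.\ $\cE^*\le s^{-1/10}\ell$.

By Lemma~\ref{lem:compress}, a.a.s.\ $X=Y_s$ satisfies $I(A;y\cap X\mid y\setminus X)\le2s^{7/10}\ell$. Lemma~\ref{lem:insert} also applies to $X$ and $R'$ w.o.p.

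Let $\bar w$ be the law of $A$ given $y\setminus X$. For good $y$, the law $w_y$ is supported on $\cA(y)$, so its relative entropy with respect to $\bar w$ is at least $-\log\bar w(\cA(y))$. Hence we can fix a value $y_0$ of $y\setminus X$, with its $\bar w$, such that the function
\[
d'(S)=\min\big\{N,-\log\bar w\{A:A\cup R\cup y_0\cup S\text{ is matchable}\}\big\}\qquad(S\subseteq X\cup R')
\]
has mean at most $3s^{7/10}\ell$ on $X_t$ conditioned to lie in $\gamma-y_0$.

Let $x$ be $X_{1/2}$ conditioned on the same coset, and draw $A$ independently from $\bar w$. Let $L\subseteq R'$ lie in $\Lambda$. Lemma~\ref{lem:insert} gives $\E d'(x\cup L)\le7s^{7/10}\ell$. By Jensen's inequality,
\[
\PP[A\cup R\cup y_0\cup x\cup L\text{ is matchable}]\ge\exp(-7s^{7/10}\ell)-e^{-N}\ge\exp(-s^{1/2}\ell).
\]
So $A\cup R\cup y_0\cup x$ is the required absorber.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:abs}]
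Take a random set $W$ of density $\beta$ and a disjoint reserve $R$. By \eqref{eq:deg} and Lemma~\ref{lem:IT}, the vertices of $R$ have pairwise disjoint links in $H''$ inside $W$. The union of a uniformly random subfamily of these links is an $N$-absorber. Apply Lemma~\ref{lem:amp} a bounded number of times, with fresh random sets, to obtain a $(1/N)$-absorber.

Do this twice, on disjoint random sets that avoid $Z$. Let $Y$ consist of the vertices outside $Z$ and all the sets used, so that $V\setminus Y$ has density $O(\beta)$. Let $t_1=1/4$ and $t_2=1/2$. By \eqref{eq:typ} and averaging, we can fix an outcome of each absorber and add its reserve, obtaining disjoint sets $A_1,A_2$ with
\[
\PP_{t_i}[A_i\cup y\text{ is matchable}\mid A_i+y\in\Lambda]=1-o(1)\qquad(i=1,2).
\]

Given $S$, let $L=S\setminus(Y\cup A_1\cup A_2)$. Choose $y\subseteq Y$ uniformly subject to $A_1+y+L\in\Lambda$. Apply Lemma~\ref{lem:insert} to $Y$ and $V\setminus Y$, with $d(T)$ the indicator that $A_1\cup T$ is not matchable. It shows that $A_1\cup y\cup L$ is matchable with probability $1-o(1)$.

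Since $S\in\Lambda$, the set $Y\setminus y$ is uniform subject to $A_2+(Y\setminus y)\in\Lambda$. So $A_2\cup(Y\setminus y)$ is also matchable with probability $1-o(1)$. These two sets partition $S$.

It remains to exclude conflicts that meet both matchings. We arrange this by a change in the second construction. Carry out the first construction as above, and let $W_1$ be the union of all its random sets. In the second, call a set matchable only if it has a perfect matching in $H'$ none of whose edges lies in a conflict contained in the union of that matching and $H'[W_1]$. Lemma~\ref{lem:amp} holds for this notion with the same proof, with $w$ now also depending on $W_1$ and $H'[W_1]$. Indeed, the proof uses only two facts: adding a disjoint edge of $H''$ preserves matchability, and the matchability of a set is unaffected by an edge of $H[Y]$ not contained in it.

Similarly, in the last three paragraphs, require of the first matching that its edges outside $H'[W_1]$ lie in $H''$. The matchings given by \eqref{eq:typ} have this property, and adding an edge of $H''$ preserves it, so Lemma~\ref{lem:insert} still applies. No conflict in $H'$ contains an edge of $H''$. Hence the union of the two matchings contains no conflict.
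\end{proof}

\section{Construction of Generators}\label{s:gen}

\subsection{Transitive Hypergraphs}

The main part of (A4) follows from symmetry.

\begin{lem}\label{lem:gen}
Let $H$ be a vertex- and edge-transitive $k$-graph on $N$ vertices, of degree $D\ge1$, with codegrees at most $N^{-\eps}D$ and $m\Z^V\subseteq\Lambda$. Let $X=V_p$, where $p\ge N^{-\eps/(10k)}$. Form $\cF$ by keeping each edge of $H[X]$ independently with probability $\pi=(\log N)^{3k}/(p^{k-1}D)$. Then w.o.p.\ $\cF$ has degrees $\tO(1)$, and $\cF\cup m\Z^X$ generates $\Lambda\cap\Z^X$.
\end{lem}

\begin{proof}
The degree bound follows from (T1) and Chernoff bounds. Let $\langle\cdot\rangle$ denote the span modulo $m$, and put $T=\lceil\log^2N\rceil$.

We first show that $\langle\cF\rangle=\langle H[X]\rangle$. Define $X_0,\cF_0$ using the probabilities $p/T$ and $\pi/T$. At most $|X_0|\log_2m$ edges of $\cF_0$ lie outside the span of the others, and $\E|X_0|=o(\E|\cF_0|)$. By edge-transitivity, each edge $K$ therefore lies in $\langle\cF_0\rangle$ with probability at least $1/2$, given $K\subseteq X_0$. Under this conditioning, $(X,\cF)$ dominates the union of $T$ independent copies of $(X_0,\cF_0)$. So $K\in\langle\cF\rangle$ with probability at least $1-2^{-T}$, given $K\subseteq X$.

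Next we show that w.o.p.
\begin{equation}\label{eq:consistent}
K-K'\in\big\langle H[(X\cup K\cup K')\setminus\{v\}]\big\rangle\quad\text{for all $v$ and all edges }K,K'\ni v.
\end{equation}
This suffices. If $X\subseteq S$ and $v\notin S$, then \eqref{eq:consistent} gives $\langle H[S\cup\{v\}]\rangle\cap\Z_m^S=\langle H[S]\rangle$, and we can add the vertices outside $X$ one at a time.

Let $\phi(S)=\log_2[\Z_m^S:\langle H[S]\rangle]$, so $0\le\phi(S)\le|S|\log_2m$. Call $v\notin S$ \emph{inconsistent} for $S$ if it has two links in $S$ whose difference is outside $\langle H[S]\rangle$. If $v$ has a link in $S$, then adding $v$ induces a surjection of the quotient groups. So $\phi$ does not increase, and it drops by at least one if $v$ is inconsistent.

For $x\ge p/T^2$, w.o.p.\ every vertex has $(1\pm\frac12)x^{k-1}D$ links in $V_x$. Integrate Russo's formula for $\E\phi(V_x)$ over $[p/T^2,p/T]$. We find an $x$ in this interval at which any given $v$ is inconsistent for $V_x\setminus\{v\}$ with probability $O(1/T)$.

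Let $\psi_v(K,K')$ be the probability that the inclusion in \eqref{eq:consistent} fails with $V_x$ in place of $X$. Counting pairs of links in $V_x$ gives
\[
\sum_{K,K'\ni v}x^{2k-2}\psi_v(K,K')=o(x^{2k-2}D^2).
\]
Every orbit of incident pairs $(v,K)$ contains at least a $1/k$ fraction of these pairs. Hence for \emph{every} such pair, the average of $\psi_v(K,K')$ over $K'$ is $o(1)$.

Given $K,K'\ni v$, at least $D/2$ edges $K''\ni v$ therefore have $\psi_v(K,K''),\psi_v(K',K'')\le1/2$. Since $X$ dominates the union of $T$ independent copies of $V_x$, w.o.p.\ all these pairs satisfy the inclusion. By (T1), w.o.p.\ one such $K''$ has its link in $X$. Subtracting the two relations gives \eqref{eq:consistent}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:transitive}]
Take $c_K=1/D$, $M=N^\eta$ and no conflicts. We check (A1)--(A4) with $\eps/2$ in place of $\eps$ and a larger $b$. Conditions (A1) and (A3) are immediate.

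Move the given decoder to each vertex $u$ by a uniformly random automorphism among those that do so. Summed over $u$, the probability that these decoders touch a given vertex is at most $kb$. To decode $v$, choose a uniform edge $K\ni v$, write $m\{v\}=mK-\sum_{u\in K\setminus\{v\}}m\{u\}$, and substitute these decoders. The result touches any other vertex with probability $O(N^{-\eps})$. By edge-transitivity, each edge appears $O(1/D)$ times in expectation, summed over $v$. This gives (A2).

For (A4), condition the decoders to lie in $Y$, as in Lemma~\ref{lem:inverse}. Take $\cZ=\cF$ from Lemma~\ref{lem:gen} with $p=\beta s$, each edge being its own certificate. Given $Y$, an edge lies in $\cF$ with probability at most $s^k\pi=N^{o(1)}s/D$.

An integral perfect matching exists exactly when $V\in\Lambda$, and then Theorem~\ref{thm:abs} applies to $S=V$. The converse is trivial.
\end{proof}

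\subsection{Clique Templates}

From now on, $G$ is as in Theorem~\ref{thm:spread}. We call its vertices \emph{points}, and \emph{edge} means an $r$-set. Put $k=\binom qr$, $D=n^{q-r}$, $N=n^r$ and $d_0=\binom{q+r-1}{r-1}$. Take $m$ from Theorem~\ref{thm:GJW}.

A \emph{common neighbor} of some $(r-1)$-sets is a point that forms an edge with each of them. A finite or countable $r$-graph is \emph{rich} if any family of at most $d_0$ such sets has at least $3q$ common neighbors. The next proof uses the octahedral relations of~\cite{GJ,W73}.

\begin{lem}\label{lem:rich}
Let $J$ be rich. If a vector supported on $J$ is an integer combination of cliques of the complete $r$-graph on the same points, then it is an integer combination of cliques of $J$.
\end{lem}

\begin{proof}
Adding edges preserves richness, so we may remove the non-edges that are used one at a time. It suffices to show that $K-K'\in\Lambda(\cK(J))$ whenever $e\notin J$ and $K,K'$ are cliques of $J\cup\{e\}$ containing $e$. Let $S$ be their set of common points. We use downward induction on $|S|$.

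Suppose $|S|=q-1$. Write $e=\{x_1,\dots,x_r\}$, and let $x_{r+1}$ and $x'_{r+1}$ be the remaining points of $K$ and $K'$. Choose new points $x'_1,\dots,x'_r$ in turn so that $S\setminus e$, together with any choice of one point from each pair $\{x_i,x'_i\}$, spans a clique of $J\cup\{e\}$. Each choice requires at most $d_0$ edges. The alternating sum of these $2^{r+1}$ cliques is zero, because every $r$-set misses some pair. Only $K$ and $K'$ contain $e$, and they have opposite signs.

If $|S|\le q-2$, take points $x$ of $K$ and $x'$ of $K'$ outside $S$. Choose a common neighbor $u$ of all $(r-1)$-subsets of $S\cup\{x,x'\}$. Extend $S\cup\{x,u\}$ and $S\cup\{x',u\}$ to cliques $K_1$ and $K_2$, and apply induction along $K,K_1,K_2,K'$.
\end{proof}

A \emph{template} is a finite $r$-graph obtained from a \emph{root} $r$-graph by adding points one at a time, each forming at most $d_0$ edges with earlier points. Any root extends in this way to a countable rich $r$-graph. So if a vector supported on the root is an integer combination of cliques of some complete $r$-graph, Lemma~\ref{lem:rich} expresses it through the cliques of some template.

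We use two particular templates. The \emph{decoding template} is $K_{q+r}^r$ rooted at an edge. The \emph{exchange template}, which plays the role of the clique exchange in~\cite{K24}, expresses its root clique $K$ through cliques with at most $r$ root points each. To build it, extend each $e\in K$ to a clique $K_e$ using new points. Apply the preceding paragraph to $K-\sum_eK_e$ with root $\bigcup_e(K_e\setminus\{e\})$, and then restore the edges of $K$.

All our templates have size bounded in terms of $q$ and $r$. Let $\alpha>0$ be sufficiently small in terms of $q,r,g$, and let $p\ge n^{-2\alpha}$. By Chernoff bounds, w.o.p.\ any $i$ distinct $(r-1)$-sets have at most $2p^in$ common neighbors in $G_p$, for all $i$ up to a large constant. If $i\le d_0$, they have at least $\eps p^in/2$.

We extend an embedding of a root in $G_p$ \emph{randomly} by choosing each new point uniformly among the possibilities. An extension with $v$ new points and $i$ new edges then has probability $O(n^{-v}p^{-i})$. It uses a given new point with probability at most $n^{-1/2}$. For a bounded $r$-graph $T$, there are $O(n^{v(T)-q}p^{e(T)-k})$ embeddings that map a clique of $T$ to a given clique. This gives the following principle.

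\begin{enumerate}[$(\star)$]
\item If each embedding of $T$ in $G_p$ is used at most $\mu n^{-v(T)}p^{-e(T)}$ times in expectation, then each clique is used $O(\mu n^{-q}p^{-k})$ times in expectation. Random extension preserves the hypothesis up to a constant factor.
\end{enumerate}

Our first use of this is a variant of regularity boosting~\cite{GKLO}.

\begin{lem}\label{lem:frac}
$G$ has a fractional decomposition $(\bar c_K)$ in which every clique has weight $\Theta(1/D)$.
\end{lem}

\begin{proof}
Give every clique weight $\eps/(10D)$, and let $f_e\ge1-\eps/10$ be the weight that $e$ still needs. Let $h$ be a large constant. Choose a uniform set of $h$ points, and form $J$ by keeping each edge $e$ of $G$ inside it with probability $f_e$. Given $e\in J$, Chernoff bounds show that $\delta(J)\ge(\delta^*_{q,r}+\eps/2)h$ with probability at least $1-1/h$. When this degree bound holds, let $\phi_J$ be a fractional decomposition of $J$. Otherwise let $\phi_J=0$.

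Add $\binom nr\binom hr^{-1}\E\phi_J$ to the weights. They are now $O_h(1/D)$, and each edge lacks weight at most $1/h$. Correct each deficit by a multiple of the expected decoder given by a randomly embedded decoding template. By $(\star)$ with $p=1$ and $\mu=O(n^r)$, each weight changes by $O(1/(hD))$, with a constant independent of $h$. For large $h$ this is at most $\eps/(20D)$.
\end{proof}

\subsection{A High Girth Omni-Absorber}

A \emph{conflict} is now an inclusion-minimal packing of $j$ cliques on at most $(q-r)j+r$ points, where $2\le j\le g$. Two edge-disjoint cliques share fewer than $r$ points, so $j\ge3$. By minimality, any $i$ members with $2\le i<j$ span more than $(q-r)i+r$ points. This gives the following bounds for conflicts of size $j$.
\begin{enumerate}[(C1)]
\item A clique lies in $O(D^{j-1})$ of them, of which $O(D^{j-1}/n)$ use a given further point.
\item Any $i$ cliques, where $2\le i<j$, lie in $O(D^{j-i}/n)$ of them.
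\item Each member shares at least $r+1$ points with the union of the others.
\end{enumerate}

Put $\rho=n^{-\alpha}$, $M=\rho^{-1/(10g)}$, $U=G_\rho$ and $Z=U_\beta$. Let $H=\cK(U)$ and $c_K=\rho^{1-k}\bar c_K$, and sample $H'$ as in Section~\ref{s:abs}. We extend the term \emph{blocked} to all cliques of $G$.

\begin{lem}\label{lem:blocked}
Fix $U$ satisfying the common neighbor bounds. Let $\nu$ be a measure of mass at most $2$ on cliques of $G$. Suppose that, with at most $r$ exceptions, each point lies in cliques of total mass at most $n^{-1/2}$. Then w.o.p.\ the blocked cliques have mass $O(\rho^2M^2)$.
\end{lem}

\begin{proof}
A clique $K$ lies in $O((D\rho^k)^{j-1})$ conflicts of size $j$ whose other members are in $U$. So the expected number of conflicts blocking $K$ is $O(\sum_{j=3}^g(\rho M)^{j-1})=O(\rho^2M^2)$. Integrate this count against $\nu$ and apply (T2). Each derivative of positive order has mean $O(n^{-1/2})$. This follows from (C3) for the terms in which all members other than $K$ are fixed, and from (C2) for the rest.
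\end{proof}

\begin{lem}\label{lem:designabs}
A.a.s.\ every $K_q^r$-divisible $S$ with $U\setminus Z\subseteq S\subseteq U$ has a decomposition of girth greater than $g$ using only cliques of $H'$.
\end{lem}

\begin{proof}
W.o.p.\ $U$ is rich, so every such $S$ lies in $\Lambda(H)$ by Theorem~\ref{thm:GJW} and Lemma~\ref{lem:rich}. We show that a.a.s.\ $U$ satisfies the hypotheses of Theorem~\ref{thm:abs}, with $\alpha/r$ in place of $\eps$.

Condition (A1) follows from (T1). Condition (A2) follows from the decoding template and $(\star)$ with $\mu=O(\rho n^r)$. Lemma~\ref{lem:blocked} gives the first part of (A3). The number of conflicts in $H'$ covering a given edge has mean $O(\rho^2M^3)=o(1)$, and its derivatives have mean $O(1)$. So (T2) gives the second part.

For (A4), put $p=\rho\beta$ and $x=ps\ge n^{-2\alpha}$. Then $Y$ and $X$ are distributed as $G_p$ and $G_x$. Let $\bar X$ be an independent $x$-random set of non-edges of $G$. Apply Lemma~\ref{lem:gen} to $\cK(K_n^r)$ and $X\cup\bar X$ to obtain $\cF$.

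For each $e\in\bar X$ in turn, randomly extend $e$ to a clique $K_e$ whose other edges lie in $X$. Require its new points to avoid every $K\in\cF$ containing $e$, and every $K_{e'}$ already chosen for an edge $e'$ of such a $K$. This excludes $\tO(1)$ points, so each outcome has conditional probability $O(x^{1-k}/D)$. Each edge lies in $O(x^{k-1}D)$ cliques of $X\cup\bar X$, so w.o.p.\ it lies in $\tO(1)$ of the $K_e$. Let
\[
\cZ=\{z_K:K\in\cF\},\qquad z_K=K-\sum_{e\in K\cap\bar X}K_e.
\]
Each edge is in the support of $\tO(1)$ of these vectors. The homomorphism $\Z^{X\cup\bar X}\to\Z^X$ that fixes $\Z^X$ and sends $\{e\}$ to $\{e\}-K_e$ for $e\in\bar X$ maps $K$ to $z_K$. So the group generated by $\cZ\cup m\Z^X$ contains $\Lambda(H)\cap\Z^X$. The certificates below show that the two groups are equal.

Let $T$ be the support of $z_K$, and let $i=|K\cap\bar X|$. Then $v(T)=q+i(q-r)$ and $e(T)=k+i(k-2)$. Given $Y$, a particular embedding of $T$ in $Y$ arises with probability
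\[
\tO\big(s^{e(T)}x^i(x^{1-k}/D)^{i+1}\big)=\tO(xn^r)\,n^{-v(T)}p^{-e(T)}.
\]
Obtain a certificate for $z_K$ by randomly extending $T$ to a suitable template in $Y$. Obtain decoders for the edges of $X$ in the same way. By $(\star)$, each clique is used $\tO(xn^{r-q}p^{-k})$ times in expectation, which is at most $N^{o(1)}s$ times its weight.

Finally, replace each clique in these expressions using a randomly embedded exchange template in $Y$, conditioned on the new cliques being unblocked. Lemma~\ref{lem:blocked} applies to the law of each new clique. So w.o.p.\ the conditioning event has probability at least $1/2$ for every root. Another application of $(\star)$ gives (A4).
\end{proof}

\section{Spread High Girth Nibble with Reserves}\label{s:nibble}

We now cover $G\setminus U$. We use a conflict-avoiding random greedy process, as in~\cite{BW,GKLO2,GJKKL}, with the standard device of equalizing the rates at which objects are lost. The additional point is to bound the probability of selecting an arbitrarily large given packing.

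Put $\xi=\rho^{3/2}$ and $M_0=\xi^{-10k}$. Given $U$ and $Z$, sample two further families independently. Put each clique $K$ of $G\setminus U$ in $H_0$ with probability $M_0(1-\rho)^{1-k}\bar c_K$. If $K$ has one edge in $G\setminus U$, called its \emph{base}, and all others in $Z$, put it in $H_1$ with probability $M(\rho\beta)^{1-k}\bar c_K$. Discard the blocked cliques from both families, and let $\cR=H_0\cup H_1\cup H'$.

\begin{lem}\label{lem:static}
W.o.p.\ the following hold, where only conflicts inside $\cR$ are counted.
\begin{enumerate}[(R1)]
\item Each edge of $G\setminus U$ lies in $(1\pm\xi)M_0$ cliques of $H_0$ and $(1\pm\frac12)M$ cliques of $H_1$. Each edge of $Z$ lies in $O(M/(\rho\beta))$ cliques of $H_1$.
\item If $j_0+j_1\ge1$, each clique lies in $O(M_0^{j_0}M^{j_1})$ conflicts with exactly $j_0$ other members in $H_0$ and $j_1$ other members in $H_1$.
\item Any two edges lie in $\tO(1)$ cliques of $\cR$. For a clique $K$ and an edge $e\notin K$, there are $\tO(1)$ conflicts that contain $K$ and cover $e$.
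\item If $K_1$ and $K_2$ share at most $r$ points, then $\tO(1)$ other cliques lie both in a conflict with $K_1$ and in a conflict with $K_2$.
\end{enumerate}
\end{lem}

\begin{proof}
Part (R1) follows from (T1), Lemma~\ref{lem:blocked} and Chernoff bounds. For the rest we apply (T2) given $U$ and $Z$. All sampling probabilities are at most $n^{1/(4g)}/D$, as $\alpha$ is small. By (C2), once two cliques of a conflict are fixed, the expected number of completions is $O(1)$. This bounds all derivatives of positive order for the conflict counts in (R2) and (R3).

The mean in (R2) has the stated order by the common neighbor bounds, which hold equally when some edges are required to lie in $U$ and others in $Z$. The means in (R3) are $o(1)$, since an extra point is prescribed.

For (R4), we count pairs of conflicts $C_1\ni K_1$ and $C_2\ni K_2$ that share a further clique. By (R3) we may assume $K_2\notin C_1$ and $K_1\notin C_2$. The expected number of choices for $C_1$ is $O(n^{1/4})$. If $C_2\setminus\{K_2\}\not\subseteq C_1$, then (C2) gives a further factor $O(n^{-3/4})$. Otherwise, (C3) shows that $C_1$ uses a point of $K_2$ outside $K_1$, and (C1) applies. So the mean is $o(1)$. A derivative of positive order fixes a second clique in one of the two conflicts. Completing that conflict first and then the other shows that its mean is $O(1)$.
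\end{proof}

\begin{thm}\label{thm:spreadnibble}
Fix an outcome satisfying \textup{(R1)--(R4)}. There is a random procedure that w.o.p.\ succeeds in finding $\cM_0\subseteq H_0$ and $\cM_1\subseteq H_1$ such that $\cM_0\cup\cM_1$ is a packing covering $G\setminus U$, and every conflict in $\cM_0\cup\cM_1\cup H'$ lies in $H'$. Moreover, for all $\cS_0$ and $\cS_1$,
\[
\PP[\text{success},\ \cS_0\subseteq\cM_0,\ \cS_1\subseteq\cM_1]\le O(1/M_0)^{|\cS_0|}\,O(1/M)^{|\cS_1|}.
\]
\end{thm}

\begin{proof}
\emph{The process.} Let $C_1$ be a large constant. For $0\le t\le T:=\log(1/\xi)$, put
\[
x=e^{-t},\qquad h=e^{-C_1(1-x)},\qquad\Delta=M_0x^{k-1}h\ge M_0^{0.9},\qquad\lambda=(1-3\xi)/\Delta.
\]
Initially all edges of $G\setminus U$ are \emph{alive} and all cliques of $H_0\cup H_1$ are \emph{open}. A clique of $H_0$ is \emph{available} if it is open and its edges are alive. An available clique $K'$ \emph{threatens} $K\ne K'$ if some conflict consists of $K$, $K'$, and cliques that are already selected or lie in $H'$.

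Each available clique is selected at rate $\lambda$. This kills its edges and closes the cliques it threatens. In addition, each alive edge is killed on its own at the rate that brings its total death rate to $1$. Each open clique is closed on its own at the rate that brings its total closing rate to $C_1x$.

The process \emph{fails} and stops if the number of available cliques at some alive edge leaves $(1\pm2\xi)\Delta$, or if some clique is threatened by more than $C_1x\Delta$ others. Until then the additional rates are nonnegative, and those for edges are at most $5\xi$. Let $\cM_0$ be the set of selected cliques. Call an edge \emph{leftover} if it is killed on its own or is alive at time $T$.

\medskip\noindent\emph{Upper tails.} Consider $\tO(1)$ edges and $\tO(1)$ cliques, the latter pairwise sharing at most $r$ points. By (R3) and (R4), only $\tO(1)$ selections can kill or close two of these objects at once. So, before failure, the rate of losing at least one object is the sum of their individual rates minus $\tO(\lambda)$.

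It follows that they all survive until prescribed times, with no earlier failure, with probability at most twice the product of the corresponding values of $x$ for edges and $h$ for cliques. We may also prescribe a selection or a solitary death at one of these times, multiply by its rate, and integrate. Thus, for disjoint cliques and edges, joint probabilities are at most twice the product of the following factors:
\[
x^kh\ \text{ (available at time $t$)},\qquad1/M_0\ \text{ (selected)},\qquad6\xi\ \text{ (leftover)}.
\]
Now consider a sum of indicators of such events, each overlapping $\tO(1)$ others, whose product bounds sum to at most $\mu$. Counting sequences of $\lceil\log^2n\rceil$ non-overlapping terms and applying Markov's inequality shows that w.o.p.\ the sum is at most $2\mu+\tO(1)$.

We apply this three times, bounding overlaps by (R3). It suffices to test availability at multiples of $1/\log n$, since $x$ and $\Delta$ change by a factor $1+o(1)$ between these times.
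\begin{enumerate}[(P1)]
\item Each clique is threatened by $O(x\Delta)$ others, with a constant independent of $C_1$. Indeed, (R2) gives $\mu=\sum_{j_0}O(M_0^{j_0})x^khM_0^{1-j_0}$.
\item Let $C_2=\log(6k^2)$. For every edge $e$ and $t\le T-C_2$, at most $\Delta/(2k)$ cliques through $e$ are available at time $t$ and have another edge alive at time $t+C_2$. Here we ignore whether $e$ survives, and regard two cliques as overlapping if they share another edge. This gives $\mu\le ke^{-C_2}\Delta$.
\item Call two cliques of $H_1$ with different bases \emph{adjacent} if they share an edge, or lie together in a conflict inside $\cM_0\cup H_1\cup H'$. Each is adjacent to $\tO(1)$ cliques with leftover bases. Here (R1) and (R2) give $\mu=O(\xi M/(\rho\beta)+\xi M^g)=o(1)$.
\end{enumerate}

\noindent\emph{Degrees.} Fix an edge $e$, and let $N_e$ count the available cliques through it. We follow $N_e/\Delta$ until failure, freezing it just before $e$ dies. Each such clique is lost, by transitions that do not kill $e$, at rate $k-1+C_1x-\tO(\lambda)$. Also $\Delta'/\Delta=-(k-1+C_1x)$. By (R3), a transition changes $N_e$ by $\tO(1)$.

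So the total drift, the jumps and the predictable quadratic variation of $N_e/\Delta$ are all $\tO(M_0^{-0.9})$. By (T4), w.o.p.\ this ratio stays within $\xi/2$ of its initial value. Together with (P1), this shows that w.o.p.\ the process does not fail, if $C_1$ is large.

Similarly, the number of open cliques of $H_1$ through $e$, divided by $Mh$, is a martingale whose jumps and predictable quadratic variation are $\tO(1/M)$. So w.o.p.\ at least $e^{-C_1}M/4$ of these cliques remain open at time $T$. Declare \emph{success} if all these events hold.

\medskip\noindent\emph{Spread.} Fix a packing $\cS_0\subseteq H_0$, of any size, and selection times $(t_K)_{K\in\cS_0}$. Let $E_t$ be the set of edges in cliques with $t_K>t+C_2$. In a successful run with these selection times, (P2) implies the following at each time $t$: every $e\in E_t$ is alive and lies in at most $\Delta/(2k)$ available cliques containing another member of $E_t$.

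For fixed $(t_K)$, this is a property of the state at time $t$. Whenever it holds before failure, transitions that kill exactly one member of $E_t$ have total rate at least $(1-\frac1{2k})|E_t|$. None of them may occur. So the joint density of the selection times, on success, is at most
\[
\prod_{K\in\cS_0}\lambda(t_K)\,e^{-(k-1/2)(t_K-C_2)}=\prod_{K\in\cS_0}O\big(e^{-t_K/2}/M_0\big).
\]
Integration gives $O(1/M_0)^{|\cS_0|}$.

\medskip\noindent\emph{Covering the leftover.} By (P3) and Lemma~\ref{lem:IT}, we can choose an open clique of $H_1$ through each leftover edge, with no two adjacent. We can do so in such a way that the chosen set $\cM_1$ is $O(1/M)$-spread given the run.

Consider a conflict in $\cM_0\cup\cM_1\cup H'$. By the definition of adjacency it has at most one member in $\cM_1$. If it had exactly one member outside $H'$, that member would be blocked. If it had two or more, the last one chosen would have been closed when the second last was selected. So the conflict lies in $H'$.
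\end{proof}

\section{Proof of Theorem~\ref{thm:spread}}\label{s:proof}

\begin{proof}[Proof of Theorem~\ref{thm:spread}]
Sample $U,Z,H',H_0,H_1$, and run the procedure of Theorem~\ref{thm:spreadnibble}. Let $\mathcal G$ be the event that the conclusions of Lemmas~\ref{lem:designabs} and~\ref{lem:static} hold and the procedure succeeds. Then $\PP[\mathcal G]=1-o(1)$.

On $\mathcal G$, the edges not covered by $\cM_0\cup\cM_1$ form a divisible $r$-graph $S$ with $U\setminus Z\subseteq S\subseteq U$. So $S$ has a conflict-free decomposition $\cM_2\subseteq H'$. Then $\cM=\cM_0\cup\cM_1\cup\cM_2$ is a decomposition of $G$ of girth greater than $g$.

Let $\cS$ be a packing, and partition it into $\cS_0,\cS_1,\cS_2$. Its cliques are edge-disjoint, so, averaging also over $U$ and $Z$,
\[
\PP[\cS_0\subseteq H_0,\ \cS_1\subseteq H_1,\ \cS_2\subseteq H']\le O(M_0/D)^{|\cS_0|}\,O(M/D)^{|\cS_1|}\,O(\rho M/D)^{|\cS_2|}.
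\]
Multiply by the bound in Theorem~\ref{thm:spreadnibble}, use $\rho M\le1$, and sum over the $3^{|\cS|}$ partitions. This gives $\PP[\mathcal G,\ \cS\subseteq\cM]\le O(1/D)^{|\cS|}$. Hence the law of $\cM$ conditioned on $\mathcal G$ is $O(n^{r-q})$-spread.
\end{proof}

\end{document}
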